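\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Vr}{V_{\mathrm{reg}}}

\title[Effective bounds for isotropic divisors]{Effective bounds for isotropic divisors on irreducible symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be an irreducible symplectic manifold of any deformation type and $L$ a primitive isotropic line bundle on $X$. We give a numerical criterion for a deformation of $(X,L)$ to be a Lagrangian fibration. The constant in the criterion is computed from the singular fibres, and it is optimal whenever the fibration deforms to one with a section. The remaining deformations form finitely many smooth hypersurfaces, whose classes we bound explicitly when $b_2(X)\ge5$. We also obtain an effective bound for the squares of MBM classes, which is sharp for $K3^{[n]}$-type.
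\end{abstract}
\maketitle

\section{Introduction}

We first fix the objects of this note.

\begin{defn}
An irreducible symplectic manifold is a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$.
\end{defn}

We write $\dim X=2n$ and $\Lambda=H^2(X,\mathbb Z)$, and we denote by $q$ the primitive integral Beauville--Bogomolov form. Classes of curves are regarded as elements of the dual lattice $\Lambda^\vee\subset H^2(X,\mathbb Q)$. Let $\varepsilon_X$ be the exponent of $\Lambda^\vee/\Lambda$. By \cite{Fuj87} and \cite[(1.11)]{Huy99}, there are positive constants $c_X$ and $\kappa_X$, invariant under deformation, such that
\begin{equation}\label{fujiki}
\int_X\alpha^{2n}=(2n-1)!!\,c_X\,q(\alpha)^n,\qquad
\int_Xc_2(X)\,\alpha^{2n-2}=(2n-3)!!\,\kappa_X\,q(\alpha)^{n-1}.
\end{equation}
For $K3^{[n]}$-type, $c_X=1$ and $\kappa_X=6(n+3)$.

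\begin{defn}
Let $L$ be a line bundle on $X$. We call $(X,L)$ an isotropic pair if $c_1(L)$ is primitive, $q(L)=0$ and $q(L,\omega)>0$ for K\"ahler classes $\omega$. Its divisibility is the positive generator of $q(L,\Lambda)$. Two pairs have the same type if a parallel transport operator maps one first Chern class to the other.

The bundle $L$ defines a Lagrangian fibration if $L\cong f^*\mathcal O(1)$ for a surjective morphism $f:X\to\mathbb P^n$ with connected Lagrangian fibres. It defines a rational Lagrangian fibration if this holds on an irreducible symplectic manifold bimeromorphic to $X$.
\end{defn}

Let $\pi:(\mathfrak X,\mathfrak L)\to\Def(X,L)$ be the universal deformation of an isotropic pair, with reference point $o$. Let $\Vr$ and $V$ be the sets of points $t$ at which $\mathfrak L_t$ defines a Lagrangian fibration and a rational Lagrangian fibration, respectively. Let $\Def(X,L)_{\mathrm{mov}}$ be the set of $t$ at which $c_1(\mathfrak L_t)$ lies in the closure of the birational K\"ahler cone.

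\begin{theorem}[Matsushita {\cite[Theorem 1.2]{Mat17}}]\label{matsushita}
If $V$ is not empty, then $V=\Def(X,L)_{\mathrm{mov}}$, the set $\Vr$ is open and dense, and its complement lies in a countable union of hypersurfaces.
\end{theorem}

Related results are in \cite{KV14}, \cite{SV24b} and \cite[Theorem 4]{DIKM24}. The last of these describes the locus where $L$ is not nef as a countable union of hypersurfaces. The hypothesis $V\neq\emptyset$ has recently been removed.

\begin{theorem}\label{syz}
If $(X,L)$ is an isotropic pair and $L$ is nef, then $L$ defines a Lagrangian fibration.
\end{theorem}

Here semiampleness is due to OpenAI \cite{OAI26a} and to Engel and Mauri \cite{EM26}. The base is $\mathbb P^n$ by \cite{OAI26b}; see also \cite{Liu26}. The class $f^*\mathcal O(1)$ is primitive by \cite{KOS26} and \cite{KV26}.

Thus $\Vr$ is the nef locus and $V$ is the movable locus. It remains to determine these loci. For the known deformation types one can use explicit descriptions of the K\"ahler cone, such as \cite{BM14}, \cite{BHT15} and \cite{Mon15}. We give an effective answer which does not depend on knowing the deformation type. To state it, we need one invariant.

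\begin{defn}\label{gamma}
A Lagrangian fibration $f$ defined by $L$ is generic if $\NS(X)_{\mathbb Q}\cap L^\perp=\mathbb QL$. Let $f$ be generic and let $\ell\subset\mathbb P^n$ be a general line. A singular fibre $X_p$, $p\in\ell$, is ruled by rational curves of a single class $\lambda_pL$. It is locally a product of a smooth germ and a plane curve germ, whose Milnor number at every singular point is the same number $\mu_p\in\{1,2,3,4\}$ (Lemma \ref{fibres}). We put
\[
\gamma(f)=\frac1{12}\sum_{p}\mu_p\lambda_p .
\]
For an isotropic pair $(X,L)$, we let $\gamma(X,L)$ be the least value of $\gamma(f)$ on the generic fibrations defined by pairs of the same type.
\end{defn}

A very general point of $\Def(X,L)$ gives a generic fibration. The least value exists because $\lambda_pL\in\Lambda^\vee$. For a rational $(1,1)$-class $R\notin\mathbb QL$, we denote by $\Def(X,L,R)$ the smooth hypersurface of $\Def(X,L)$ along which $R$ stays of type $(1,1)$. Our result is the following.

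\begin{theorem}\label{main}
Let $(X,L)$ be an isotropic pair of divisibility $d$, and put $\gamma=\gamma(X,L)$.
\begin{itemize}
\item[(1)] A point $t$ belongs to $\Vr$ if and only if $\mathfrak X_t$ carries a K\"ahler class $\omega$ with
\[
q(\omega)\ge\gamma\,q(\omega,\mathfrak L_t)^2 .
\]
If $\mathfrak X_t$ carries a K\"ahler class with $q(\omega)\ge\frac2d\,q(\omega,\mathfrak L_t)^2$, then $t\in V$.
\item[(2)] We have $\gamma\le c_X\kappa_Xd^{2n-2}/12$. If some pair of the same type defines a Lagrangian fibration with a holomorphic section, then no smaller constant can replace $\gamma$ in (1) for all pairs of this type.
\item[(3)] Let $\omega$ be a K\"ahler class on $X$. After shrinking $\Def(X,L)$, there are finitely many primitive $(1,1)$-classes $R_1,\dots,R_r\in\Lambda^\vee$ and an integer $0\le r'\le r$ such that
\[
\Def(X,L)\setminus\Vr=\bigcup_{i\le r}\Def(X,L,R_i),\quad
\Def(X,L)\setminus V=\bigcup_{i\le r'}\Def(X,L,R_i).
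\]
They satisfy $q(R_i,L)<0<q(R_i,\omega)$ and $0<-q(R_i)\le\gamma\,q(R_i,L)^2$. If $b_2(X)\ge5$, then moreover
\[
-q(R_i)\le K,\qquad q(R_i,\omega)<\frac K2\,q(L,\omega),\qquad\text{where }K=\frac{c_X\kappa_X\varepsilon_X^{2n}}3 .
\]
\end{itemize}
\end{theorem}

Only finitely many $(1,1)$-classes in $\Lambda^\vee$ satisfy all the inequalities in (3). In the remaining case $b_2(X)=4$, the space $\Def(X,L)$ is a disk, and (3) says that every $t\ne o$ lies in $\Vr$.

\begin{remark}
Let $X$ be the Hilbert scheme of $n$ points on an elliptic $K3$ surface with a section, and let $L$ define the induced fibration. This fibration has a section, and a line in it has square $-(n+3)/2$ by \cite{HT10}. The proof of (2) then gives $\gamma=(n+3)/2$, so the inequality in (2) is an equality.

The constant $2/d=2$ is also optimal here. Let $E$ be the divisor of subschemes which meet the section of the surface. The isotropic class $L+E$ is not movable, since $q(L+E,E)=-1$. On the other hand the nef class $\alpha=2L+E$ has $q(\alpha)=2$ and $q(\alpha,L+E)=1$.
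\end{remark}

The walls of the K\"ahler cone are orthogonal to the MBM classes of Amerik and Verbitsky (see Lemma \ref{mbm}). They proved by homogeneous dynamics that primitive MBM classes have bounded square when $b_2\ge5$ \cite{AV17,AV20}. That method gives no explicit bound. Our argument gives one.

\begin{corollary}\label{walls}
Let $X$ be an irreducible symplectic manifold with $b_2(X)\ge5$, and let $R$ be an MBM class which is primitive in $\Lambda^\vee$. Then $q(R)\ge-c_X\kappa_X\varepsilon_X^{2n}/3$. If $\Lambda$ is even and contains a unimodular hyperbolic plane, then
\[
q(R)\ge-\frac{c_X\kappa_X}{12}.
\]
\end{corollary}

For $K3^{[n]}$-type the last bound is the sharp bound $-(n+3)/2$, predicted in \cite{HT10} and proved through moduli of stable objects in \cite{BM14,BHT15,Mon15}.

\begin{remark}
The finiteness in Theorem \ref{main} (3), without the inequalities, is the easy part: for $b_2\ge5$ it can also be derived from \cite{AV17,AV20}. The work lies in the constants. We do not know whether $\gamma$ is optimal for types without a section, or whether $\gamma\le(n+3)/2$ always holds. The constant $K$ is not optimal in general.
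\end{remark}

The main step is an exact formula for the square of the pull-back of an ample class under fibrewise multiplication by $k$ (Proposition \ref{formula}). Letting $k$ tend to infinity is Tate's construction of the canonical height. The correction term at a node is of the kind computed for the universal elliptic curve in \cite{BKK16}. The use of $c_2(X)$ to count singular fibres follows Sawon \cite{Saw08}.

\section{Multiplication maps of Lagrangian fibrations}

In this section $f:X\to\mathbb P^n$ is a generic Lagrangian fibration defined by $L$, and $F$ is a smooth fibre. Let $\ell$ be a general line. Then $Y=f^{-1}(\ell)$ is smooth. Polarizing (\ref{fujiki}), we obtain for every class $P$ with $q(P,L)>0$
\begin{equation}\label{height}
P^n\cdot F=n!\,c_X\,q(P,L)^n,\qquad
h(P):=\frac{P^{n+1}\cdot Y}{(n+1)\,P^n\cdot F}=\frac{q(P)}{2q(P,L)} .
\end{equation}

Near a point $p\in\ell$ we choose coordinates $t,s_1,\dots,s_{n-1}$ centred at $p$ such that $\ell=\{s=0\}$. Their Hamiltonian vector fields $v_0,v_1,\dots,v_{n-1}$ are complete, commute and are tangent to the fibres. They act by translations on the smooth fibres, and they are independent wherever $f$ is smooth. Since $Y$ is smooth, $v_1,\dots,v_{n-1}$ are independent everywhere on $Y$ near $X_p$. They generate a locally free action of $\mathbb C^{n-1}$. Hence $Y$ is locally $S\times\mathbb C^{n-1}$, where $S$ is a smooth surface germ and $t$ is a function on $S$.

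A line bundle to which this action lifts is translation invariant on every compact orbit. It is therefore numerically trivial there. We use this several times.

We begin with the structure of the singular fibres, which is due to Hwang and Oguiso \cite{HO09}; compare \cite[Corollary 1.2]{KOS26}.

\begin{lemma}\label{fibres}
Let $X_p$, $p\in\ell$, be a singular fibre and $Z_p$ its reduced singular locus.
\begin{itemize}
\item[(1)] The fibre $X_p$ is reduced, and $Z_p$ is a disjoint union of compact orbits of $\mathbb C^{n-1}$. In suitable coordinates on $S$, either $t=xy$ at every point of $Z_p$, or $Z_p$ is connected and $t$ is $y^2-x^3$, $y^2-x^4$ or $y^3-x^3$. In these four cases $\mu_p=1,2,3,4$, respectively.
\item[(2)] The normalization $\Gamma$ of a component of $X_p$ is a $\mathbb P^1$-bundle over a torus. The reduced preimage $\Sigma\subset\Gamma$ of $Z_p$ is \'etale over this torus, of degree two if $\mu_p=1$ and of degree one otherwise. The fibres of all these bundles have the same class $\lambda_pL$ in $X$.
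\item[(3)] Put $\nu_p=1,1,2,3$ in the four cases. For every line bundle $P$ on $X$,
\begin{equation}\label{volume}
P^n\cdot F=n\,\nu_p\lambda_p\,q(P,L)\,(P^{n-1}\cdot Z_p).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be a prime divisor of $X$ which does not dominate $\mathbb P^n$. Then $E\cdot L^n=0$, so $q(E,L)=0$ by (\ref{fujiki}). As $f$ is generic and $L$ is primitive, $\mathcal O(E)$ is a power of $L$. Thus $E$ is the pull-back of a hypersurface. It follows that the pull-back of every prime divisor is reduced and irreducible. In particular $X_p$ is reduced. The local product structure shows that $Z_p$ is a finite union of compact orbits and that $\Gamma$ is smooth.

By \cite[Theorem 1.3 and Propositions 3.6--3.8]{HO09}, the Albanese map of $\Gamma$ is a $\mathbb P^1$-bundle over a torus of dimension $n-1$. Let $C$ be a fibre. By adjunction $-K_\Gamma=\sum m_i\Sigma_i$, where the $\Sigma_i$ are the components of $\Sigma$ and the $m_i\ge1$ are the conductor exponents of the corresponding branches. So $\sum m_i(\Sigma_i\cdot C)=2$. Some orbit $\Sigma_i$ dominates the torus. Hence $\mathbb C^{n-1}$ acts transitively on the torus, and all $\Sigma_i$ are \'etale over it.

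The plane curve singularities with all $m_i\le2$ are the node, for which $m_i=1$, and the cusp, the tacnode and the ordinary triple point, for which $m_i=2$. Since $X_p$ is connected, we obtain (1) and the degrees in (2).

The class of $C$ is a rational $(1,1)$-class orthogonal to $L$, so it is a multiple of $L$. Let $D$ be the component of the discriminant through $p$. Since $f^{-1}(D)$ is irreducible, the manifolds $\Gamma$ over general points of $D$ form a connected smooth family. So the class of $C$ does not depend on $\Gamma$.

Finally $\Sigma^2\equiv0$, and $P|_\Gamma$ is numerically the sum of $\frac{P\cdot C}{\Sigma\cdot C}\Sigma$ and a class from the torus. Therefore
\[
P^n\cdot\Gamma=n\,\frac{P\cdot C}{\Sigma\cdot C}\,(P^{n-1}\cdot\Sigma).
\]
Summing over all $\Gamma$ gives (3).
\end{proof}

At a nodal fibre we need better coordinates.

\begin{lemma}\label{circle}
Assume that $\mu_p=1$. Over a neighbourhood of $p$ there is an action of $\mathbb C^*$ on $Y$, by translations on the smooth fibres, with the following properties. Its fixed points in $X_p$ are the points of $Z_p$. At each of them there are coordinates $(x,y,\theta_1,\dots,\theta_{n-1})$ of weights $(1,-1,0,\dots,0)$ such that $t=xy$ and $v_i=\partial/\partial\theta_i$ for $i\ge1$. The other orbits in $X_p$ are free, and their closures are the images of the rulings.
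\end{lemma}

\begin{proof}
At a point $z\in Z_p$ take any coordinates with $t=xy$ and $v_i=\partial/\partial\theta_i$. Modulo $v_1,\dots,v_{n-1}$ we have $v_0=u\,(x\partial_x-y\partial_y)$. The function $u$ has no zero outside $Z_p$, so it is a unit. Hence the frame $\eta_0,\dots,\eta_{n-1}$ dual to $v_0,\dots,v_{n-1}$ consists of relative logarithmic forms. Put
\[
\rho=\sum_i\Bigl(\frac1{2\pi\sqrt{-1}}\oint\eta_i\Bigr)v_i,
\]
where we integrate over the loop $|x|=\mathrm{const}$, $y=t/x$, $\theta=0$. The coefficients are holomorphic functions of $t$. On a smooth fibre $2\pi\sqrt{-1}\rho$ is a period. So $\rho$ generates an action of $\mathbb C^*$, which commutes with the $v_i$.

At $t=0$ the coefficients are residues. Thus $\rho$ agrees with $x\partial_x-y\partial_y$ at $z$ as a logarithmic vector field. So $z$ is fixed with weights $(1,-1,0,\dots,0)$, and $\rho$ has no zero on $X_p\setminus Z_p$. Linearize the action at $z$, and let $S$ be the plane of weights $\pm1$. On $S$ the function $t$ is $xy$ times an invariant unit. Absorbing this unit into $x$ and moving $S$ by $\mathbb C^{n-1}$, we obtain the coordinates at $z$. They can be transported to every point of the orbit of $z$.

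On a bundle $\Gamma$ through $z$ the action has a fixed point, so it is trivial on the base torus. It acts on each ruling with weights $\pm1$ at the two points of $\Sigma$. As $t$ is invariant, the weights on $Y$ at both points are $(1,-1,0,\dots,0)$, and the same linearization applies. We conclude by the connectedness of $X_p$.
\end{proof}

For the rest of this section we assume that $X$ is projective. Its Picard number is then two. Choose a rational multisection of $f$, which meets a general fibre in points $x_1,\dots,x_m$. For $k\ge2$ with $k\equiv1\pmod m$, the formula
\[
\phi_k(x)=x+\frac{k-1}m\sum_{i=1}^m(x-x_i)
\]
defines a rational map $\phi_k:X\dashrightarrow X$ over $\mathbb P^n$ of degree $k^{2n}$. It is holomorphic along the smooth fibres, because they contain no rational curves. It satisfies $\phi_k(x+a)=\phi_k(x)+ka$ for translations $a$.

Fix a very ample line bundle $M$. Let $N_k$ be the line bundle which extends $\phi_k^*M$ from the domain of $\phi_k$. Since $N_k|_F\equiv k^2M|_F$, we have $q(N_k,L)=k^2q(M,L)$. We choose $\ell$ so that the indeterminacy locus meets $Y$ in codimension at least two. The smooth locus of $X_p$ is a union of open orbits of the flows. So $\phi_k|_Y$ is holomorphic along it, and maps it into itself because $f\circ\phi_k=f$.

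We now resolve $\phi_k|_Y$. For a singular fibre $X_p$, put $e_p=k$ if $\mu_p=1$ and $e_p=12/\mu_p$ otherwise. Choose a finite covering $\ell'\to\ell$ whose ramification index is $e_p$ at every point over $p$, for all such $p$. For instance, adjoin an $e_p$-th root of a linear function vanishing at $p$, for each $p$, with the point at infinity general. Locally $Y\times_\ell\ell'$ is the product of $\mathbb C^{n-1}$ and the surface $\tau^{e_p}=t(x,y)$. The minimal resolutions of these surfaces glue to a resolution
\[
Y'\to Y\times_\ell\ell',
\]
to which the local actions lift. Its fibre at a point over $p$ is as follows.

If $\mu_p=1$, the surface singularity is of type $A_{k-1}$. Over each component of $Z_p$ there is a chain of $\mathbb P^1$-bundles $\Gamma_1,\dots,\Gamma_{k-1}$. At the double points of the fibre there are coordinates $(x',y',\theta')$ as in Lemma \ref{circle}, with $\tau=x'y'$.

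If $\mu_p=2,3,4$, the surface singularity is simple elliptic. It is resolved by blowing up $(x,y,\tau)$ with weights $(2,3,1)$, $(1,2,1)$, $(1,1,1)$, respectively. The fibre of $Y'$ is $G+\sum\Gamma$, where the exceptional divisor $G$ is a bundle of curves of genus one over $Z_p$. The $\Gamma$ are disjoint, and each meets $G$ transversally in its section $\Sigma$. So $\Gamma$ has degree $-1$ on its rulings, and it can be blown down along them by \cite{FN72}. The resulting fibre is a bijective image of $G$ and contains no rational curve.

Let $Y''\to\ell'$ be obtained from $Y\times_\ell\ell'$ by this resolution and blowing down at the fibres with $\mu_p>1$. We leave the fibres with $\mu_p=1$ unchanged.

\begin{lemma}\label{resolve}
The map $\phi_k$ induces a morphism $\psi:Y'\to Y''$ over $\ell'$. If $\mu_p=1$, it maps each ruling of $\Gamma_1,\dots,\Gamma_{k-1}$ with degree $k$ onto a curve of class $\lambda_pL$. If $\mu_p>1$, it contracts the rulings of every $\Gamma$.
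\end{lemma}

\begin{proof}
Where the fibre of $Y''$ contains no rational curve, $\psi$ has no indeterminacy and contracts all rational curves. So we may assume that $\mu_p=1$.

Call a component of the fibre of $Y'$ good if $\psi$ is holomorphic along its open orbit and maps this orbit into $X_p\setminus Z_p$. The components which are not exceptional are good. Let $z'$ be a double point, one of whose branches is good. By symmetry we may assume that this branch is $y'=0$.

Take $w'=(x_0',0,0)$ with $x_0'\neq0$. As $\zeta\in\mathbb C^*$ tends to $0$, the point $\psi(\zeta w')=\zeta^k\psi(w')$ tends to a point $z\in Z_p$. So we may assume that $\psi(w')$ lies on the $x$-axis of the chart at $z$. Then
\[
\psi(x_0',\tau/x_0',0)=\bigl(a(\tau),\tau^k/a(\tau),b(\tau)\bigr)
\]
with $a$ and $b$ holomorphic, $a(0)\ne0$ and $b(0)=0$. By equivariance and the identity theorem,
\[
\psi(x',y',\theta')=\bigl(a(\tau)(x'/x_0')^k,\ (x_0'y')^k/a(\tau),\ k\theta'+b(\tau)\bigr),\qquad\tau=x'y'.
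\]
Thus $\psi$ is holomorphic at $z'$, and the other branch is good. By induction along each chain, all components are good. The formula also gives the degree.
\end{proof}

We can now compute the square of $N_k$.

\begin{prop}\label{formula}
We have $q(N_k)=k^2q(M)+k^2(k^2-1)\,\gamma(f)\,q(M,L)^2$.
\end{prop}

\begin{proof}
Put $N=N_k$ and $a_p=\lambda_pq(M,L)$. So $M$ and $N$ have degrees $a_p$ and $k^2a_p$ on the rulings of $X_p$. We use the same letters for the pull-backs to $Y'$. The bundle $M-\sum a_pG$, summed over all divisors $G$, has degree zero on the curves contracted by the blowing down. It therefore descends to a line bundle $M''$ on $Y''$. Outside the exceptional divisors of $Y'\to Y\times_\ell\ell'$, the bundle $\psi^*M''$ is $N$. Hence
\begin{equation}\label{degree}
\psi^*M''=N+W,\qquad (N+W)^{n+1}=k^{2n}\Bigl(M-\sum a_pG\Bigr)^{n+1},
\end{equation}
where $W$ is an exceptional divisor. We compute the contribution of one point of $\ell'$ over $p$ to each side.

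Assume that $\mu_p>1$. By Lemma \ref{resolve}, $N+W$ has degree zero on the rulings. So $W=-k^2a_pG$ near this fibre. The cycle $G^2=-\sum\Sigma$ is supported on compact orbits and pushes forward to $-\nu_pZ_p$. In particular $G^3\equiv0$. Let $(P,a)$ be $(M,a_p)$ or $(N,k^2a_p)$. We have $P^n\cdot G=0$, because $\dim Z_p=n-1$. By (\ref{volume}),
\begin{equation}\label{additive}
(P-aG)^{n+1}-P^{n+1}=-\binom{n+1}2a^2\nu_p\,(P^{n-1}\cdot Z_p)=-\frac a2\,(n+1)\,P^n\cdot F .
\end{equation}

Assume that $\mu_p=1$. Over a component of $Z_p$, write $W=\sum w_j\Gamma_j$ and put $w_0=w_k=0$. Lemma \ref{resolve} gives $w_{j-1}-2w_j+w_{j+1}=ka_p$ for $0<j<k$. Therefore
\[
w_j=-\frac{ka_p}2\,j(k-j),\qquad\sum_{j=1}^k(w_j-w_{j-1})^2=\frac{k^3(k^2-1)}{12}\,a_p^2 .
\]
Let $Z_1,\dots,Z_k$ be the double loci of the fibre along this chain. Each maps isomorphically onto the given component of $Z_p$. Along the chain we have $W^2=-\sum(w_j-w_{j-1})^2Z_j$, $W^3\equiv0$ and $N^n\cdot W=0$. Summing over the components of $Z_p$ and using (\ref{volume}), we find that the contribution to $(N+W)^{n+1}-N^{n+1}$ is
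\begin{equation}\label{nodal}
-\binom{n+1}2\frac{k^3(k^2-1)}{12}\,a_p^2\,(N^{n-1}\cdot Z_p)=-\frac{k(k^2-1)a_p}{24}\,(n+1)\,N^n\cdot F .
\end{equation}

Let $\delta$ be the degree of $\ell'\to\ell$. There are $\delta/e_p$ points over $p$, and $N^n\cdot F=k^{2n}M^n\cdot F$. We divide (\ref{degree}) by $\delta(n+1)N^n\cdot F$ and insert (\ref{additive}) and (\ref{nodal}). The result is
\[
h(N)-k^2\sum_{\mu_p>1}\frac{\mu_pa_p}{24}-(k^2-1)\sum_{\mu_p=1}\frac{a_p}{24}=h(M)-\sum_{\mu_p>1}\frac{\mu_pa_p}{24}.
\]
Thus $h(N)=h(M)+\frac12(k^2-1)\gamma(f)q(M,L)$. By (\ref{height}), this is the assertion.
\end{proof}

The formula controls the ample cone, because $N_k$ turns out to be nef.

\begin{prop}\label{ample}
Every class $\alpha\in\NS(X)_{\mathbb R}$ with $q(\alpha,L)>0$ and $q(\alpha)>\gamma(f)q(\alpha,L)^2$ is ample. If $f$ has a holomorphic section and $R$ is the class of a line in it, then $q(R)=-\gamma(f)$.
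\end{prop}

\begin{proof}
The system $|N_k|$ has no base point on the smooth fibres. Assume that $N_k$ is not nef. We apply the cone and contraction theorems to the klt pair $(X,\epsilon D)$, where $D\in|N_k|$ and $\epsilon>0$ is small. This gives a birational contraction $g$ of a ray on which $N_k$ is negative. Its exceptional locus lies in the base locus, so it does not dominate $\mathbb P^n$. The class of a curve in a fibre of $f$ is a positive multiple of $L$, and $N_k$ is positive on it. Hence the morphism $(f,g)$ is finite.

Let $E$ be a component of the exceptional locus, $c$ its codimension and $x$ a general point of $E$. By \cite[Theorem 1.2]{Wie03} (see also \cite{Nam01}), $E$ is coisotropic, and the tangent space at $x$ of the fibre of $g|_E$ is the $c$-dimensional space $(T_xE)^{\perp}$. Let $T$ be the tangent space at $x$ of the fibre of $f|_E$. It is isotropic, because all fibres of $f$ are Lagrangian \cite{Mat00}. It meets $(T_xE)^\perp$ in zero, because $(f,g)$ is finite. So $T\oplus(T_xE)^\perp$ is isotropic, and $\dim T\le n-c$. This gives $\dim f(E)\ge(2n-c)-(n-c)=n$, a contradiction. Hence $N_k$ is nef.

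On the affine line $\{\alpha\in\NS(X)_{\mathbb R}:q(\alpha,L)=1\}$, the function $q(\alpha)$ is an affine coordinate which increases in the direction of $L$. By Proposition \ref{formula}, the nef classes $N_k/q(N_k,L)$ converge to the point $B$ with $q(B)=\gamma(f)$. So $B$ is nef, and $B+sL$ lies in the interior of the nef cone for $s>0$. This proves the first assertion.

If $f$ has a section, we use it to define $\phi_k$. The Hamiltonian flows identify a neighbourhood of the section with a neighbourhood of the zero section of $T^*\mathbb P^n$, and there $\phi_k$ is multiplication by $k$. So $\phi_k$ is holomorphic near the section and fixes it pointwise. Thus $q(N_k,R)=q(M,R)$, and in the limit $q(B,R)=0$. Since $q(R,L)=1$, we get $B=R-q(R)L$ and $\gamma(f)=q(B)=-q(R)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We pass from Picard number two to the general case by means of two known results.

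\begin{lemma}[{\cite[Theorems 1.17 and 1.19]{AV15}}]\label{mbm}
Every irreducible symplectic manifold has a set of rational $(1,1)$-classes of negative square, the MBM classes, which is stable under non-zero rational multiples and has the following properties.
\begin{itemize}
\item[(1)] Remove from the positive cone the hyperplanes orthogonal to the MBM classes. The K\"ahler cone is a connected component of the remaining set. Every component is the image of the K\"ahler cone of an irreducible symplectic manifold under a parallel transport operator which is a Hodge isometry.
\item[(2)] If a parallel transport operator maps an MBM class to a class of type $(1,1)$, then the image is an MBM class.
\end{itemize}
\end{lemma}

Let $(X,L)$ be an isotropic pair and $\omega$ a K\"ahler class. Applying (1) to the ray $\omega+sL$, $s\ge0$, we see that $L$ fails to be nef exactly when some MBM class $R$ satisfies
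\begin{equation}\label{separate}
q(R,L)<0<q(R,\omega).
\end{equation}
In particular $L$ is nef if $\NS(X)=\mathbb ZL$. It then defines a generic fibration by Theorem \ref{syz}.

\begin{lemma}\label{twist}
Let $L$ define a generic Lagrangian fibration $f$ on $X$, and let $R\in H^2(X,\mathbb Q)$ satisfy $q(R,L)\ne0$. Then $f$ deforms to a generic fibration $f'$ on a projective manifold on which $R$ has type $(1,1)$, and $\gamma(f')=\gamma(f)$.
\end{lemma}

\begin{proof}
The degenerate twistor family \cite{Ver15} consists of Lagrangian fibrations $X^s\to\m@thbb P^n$ with periods $\sigma+sL$, $s\in\mathbb C$. It is trivial locally over $\mathbb P^n$ \cite{AR21}, and all its members are K\"ahler \cite{SV24a}. So the singular fibres, the classes of their rulings and the space $\NS_{\mathbb Q}\cap L^\perp$ do not depend on $s$. Choose $s$ with $q(\sigma+sL,R)=0$. The span of $L$ and $R$ contains a class of positive square, so $X^s$ is projective by \cite{Huy03a}.
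\end{proof}

These combine with Section 2 to give our main inequality.

\begin{prop}\label{inequality}
Let $(X,L)$ be an isotropic pair. Let $R\in H^2(X,\mathbb Q)$ be a parallel transport of an MBM class, and assume that $q(R,L)\neq0$. Then
\[
-q(R)\le\gamma(X,L)\,q(R,L)^2 .
\]
\end{prop}

\begin{proof}
We rescale $R$ so that $q(R,L)=1$. By parallel transport and Lemma \ref{twist}, we may assume that $X$ is projective, that $L$ defines a generic fibration $f$ with $\gamma(f)=\gamma(X,L)$, and that $R$ has type $(1,1)$. By Lemma \ref{mbm}, $R$ is an MBM class. The class $\alpha=R-q(R)L$ is orthogonal to $R$, so it is not ample. We have $q(\alpha,L)=1$ and $q(\alpha)=-q(R)$. Proposition \ref{ample} gives the assertion.
\end{proof}

The last preparation concerns lattices.

\begin{lemma}\label{lattice}
Assume that $b_2(X)\ge5$. Let $R\in\Lambda^\vee$ be primitive with $q(R)<0$. Then there is a primitive isotropic vector $l\in\Lambda$ with $0<q(l,R)\le2\varepsilon_X$. If $\Lambda$ is even and contains a unimodular hyperbolic plane, we can choose $l$ of divisibility one with $q(l,R)=1$.
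\end{lemma}

\begin{proof}
For the second assertion put $Q=q/2$ and $\Lambda'=\Lambda$. For the first put $Q=q$, and let $\Lambda'\supset\Lambda$ be maximal among the lattices on which the quadratic form $Q$ takes integral values. Then $2\Lambda'\subset\Lambda^\vee$, so $2\varepsilon_X\Lambda'\subset\Lambda$.

In both cases, for every prime $p$ there is a splitting $\Lambda'\otimes\mathbb Z_p=\langle u,v\rangle\perp\Lambda''$ with $Q(xu+yv)=xy$. For a maximal lattice this holds because a $p$-adic quadratic space of dimension at least five is isotropic \cite[\S82H]{OMe63}. The isotropic vectors $v$ and $u-Q(w)v+w$, $w\in\Lambda''$, generate $\Lambda'\otimes\mathbb Z_p$.

Write $q(\Lambda',R)=g\mathbb Z$ with $0<g\le1$. A unit multiple $x_p$ of one of the above generators satisfies
\begin{equation}\label{quadric}
Q(x)=0,\qquad q(x,R)=g .
\end{equation}
Under the substitution $x=gR/q(R)+y$, this system becomes the equation $q(y)=-g^2/q(R)$ on $R^\perp$. The space $R^\perp$ has signature $(3,b_2-4)$, so it is indefinite of dimension at least four. By strong approximation \cite[Chapter 9, Theorem 1.5]{Cas78}, the system (\ref{quadric}) has a solution $x\in\Lambda'$, which can be taken close to $x_p$ for any finite set of primes.

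For the first assertion, let $l$ be the primitive vector on the ray of $2\varepsilon_Xx$. For the second we have $g=1$, so $l=x$ is primitive and its divisibility divides $\varepsilon_X$. Each $x_p$ pairs to a unit with $u$ or $v$. Approximating at the primes dividing $\varepsilon_X$ makes the divisibility one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{matsushita} and \ref{syz}, $\Vr$ is the locus where $\mathfrak L_t$ is nef, and $V=\Def(X,L)_{\mathrm{mov}}$. We identify the cohomology groups of all fibres of $\pi$ and write $L$ for $c_1(\mathfrak L_t)$.

If $t\notin V$, then by \cite[Proposition 4.2]{Huy03b} there is a prime divisor $E$ on $\mathfrak X_t$ with $q(E,L)<0$. Then $q(E)<0$ and $\mathfrak X_t$ is projective. We use two results of Markman \cite{Mar13} on such a divisor. First, the class $E^\vee=-2E/q(E)$ belongs to $\Lambda^\vee$. Second, a positive multiple of $E$ stays effective under the small deformations which keep its class of type $(1,1)$. The class $E^\vee$ satisfies (\ref{separate}) for every K\"ahler class on $\mathfrak X_t$.

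Let $\omega$ be a K\"ahler class and $R$ any $(1,1)$-class on $\mathfrak X_t$ satisfying (\ref{separate}). Put $a=-q(R,L)$ and $b=q(\omega,L)$. The class $a\omega+bR$ is orthogonal to $L$, so its square is not positive by the Hodge index theorem. That is,
\begin{equation}\label{index}
a^2q(\omega)+2ab\,q(R,\omega)\le-q(R)\,b^2 .
\end{equation}

\begin{claim}
Assertion (1) holds.
\end{claim}

\begin{proof}
If $t\notin\Vr$, take an MBM class satisfying (\ref{separate}). Then (\ref{index}) and Proposition \ref{inequality} give $q(\omega)<\gamma b^2$. If $t\in\Vr$, the K\"ahler class $\omega+sL$ satisfies the required inequality for large $s$.

If $t\notin V$, take $R=E$. Since $q(E^\vee,L)$ is a non-zero integer and $a\ge d$, we have $-q(E)\le2a\le2a^2/d$. Now (\ref{index}) gives $q(\omega)<2b^2/d$.
\end{proof}

\begin{claim}\label{topological}
We have $0<\gamma\le c_X\kappa_Xd^{2n-2}/12$.
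\end{claim}

\begin{proof}
By Lemma \ref{twist}, we may assume that $L$ defines a generic fibration $f$ with $\gamma(f)=\gamma$, and that there is a line bundle $M$ with $q(M,L)=d$. After adding a multiple of $L$, it is ample. As $Z_p$ is a union of abelian varieties, $M^{n-1}\cdot Z_p\ge(n-1)!$. So (\ref{height}) and (\ref{volume}) give $\lambda_p\le c_Xd^{n-1}$.

The critical scheme of $Y\to\ell$ has codimension two, and its cycle is $\sum\mu_pZ_p$. The Hamiltonian vector fields therefore give an exact sequence
\[
0\to f^*\Omega^1_{\mathbb P^n}|_Y\to T_Y\to f^*T_\ell\to\mathcal Q\to0,
\]
where $\mathcal Q$ is a line bundle on the critical scheme. The product of any two classes of positive degree pulled back from $\ell$ vanishes. Hence $c_2(X)|_Y=c_2(Y)=\sum\mu_pZ_p$. Polarizing (\ref{fujiki}), we obtain
\[
\sum_p\mu_p\,(M^{n-1}\cdot Z_p)=(n-1)!\,\kappa_Xd^{n-1}.
\]
So $0<\sum\mu_p\le\kappa_Xd^{n-1}$, and the claim follows.
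\end{proof}

\begin{claim}
If a pair of the same type defines a Lagrangian fibration with a holomorphic section, then $\gamma$ is optimal.
\end{claim}

\begin{proof}
We may assume that this pair is $(X,L)$. Let $R$ be the class of a line in the section. The section is a Lagrangian projective space, so it deforms over $\Def(X,L,R)$ by \cite{Voi92}. It remains a section, since $L$ restricts to $\mathcal O(1)$ on it. At a very general point of $\Def(X,L,R)$, the space $\NS_{\mathbb Q}$ is spanned by $L$ and $R$. So we may also assume that $X$ is projective and that the fibration $f$ is generic.

By Proposition \ref{ample}, $q(R)=-\gamma(f)$ and the class $B=R-q(R)L$ is nef. It lies in the positive cone, and it is not K\"ahler because $q(B,R)=0$. Hence $B$ is orthogonal to an MBM class, which must be proportional to $R$. Proposition \ref{inequality} now gives $\gamma(f)\le\gamma$, so $\gamma(f)=\gamma$.

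Choose a real $(1,1)$-class $\alpha$ close to $B$, orthogonal to no MBM class, with $q(\alpha,R)<0$. By Lemma \ref{mbm} (1), a parallel transport Hodge isometry makes $\alpha$ a K\"ahler class. It carries $(X,L)$ to an isotropic pair of the same type. There $L$ is not nef, since $-R$ satisfies (\ref{separate}). But $q(\alpha)/q(\alpha,L)^2$ can be taken arbitrarily close to $q(B)=\gamma$.
\end{proof}

This completes the proof of (2). For (3) we need a uniform bound.

\begin{claim}\label{bounded}
Let $R$ be an MBM class on a deformation of $X$. Let $l\in\Lambda$ be a primitive isotropic vector of divisibility $d(l)$ with $q(l,R)\neq0$. Then
\[
-q(R)\le\frac{c_X\kappa_X}{12}\,d(l)^{2n-2}\,q(l,R)^2 .
\]
In particular, if $b_2(X)\ge5$ and $R$ is primitive in $\Lambda^\vee$, then $-q(R)\le K$.
\end{claim}

\begin{proof}
By the surjectivity of the period map \cite[Theorem 8.1]{Huy99}, $l$ has type $(1,1)$ on some deformation of $X$. There $l$ or $-l$ gives an isotropic pair. We apply Proposition \ref{inequality} and Claim \ref{topological} to this pair. For the last assertion, choose $l$ by Lemma \ref{lattice} and note that $d(l)$ divides $\varepsilon_X$.
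\end{proof}

We now prove (3). Extend $\omega$ to a continuous family of K\"ahler classes $\omega_t$. Fix $K'>0$ and a compact neighbourhood of $o$. Consider the classes $R\in\Lambda^\vee$ with $-q(R)\le K'$ which, at some point $t$ of this neighbourhood, have type $(1,1)$ and satisfy (\ref{separate}) for $\omega_t$. Since $a\ge1$, (\ref{index}) gives
\begin{equation}\label{area}
0<q(R,\omega_t)<\frac{K'}2\,q(L,\omega_t).
\end{equation}
Reverse the sign of $q$ on the orthogonal complement of $\langle\mathrm{Re}\,\sigma_t,\mathrm{Im}\,\sigma_t,\omega_t\rangle$. This gives a positive definite form depending continuously on $t$. Its value on $R$ is $2q(R,\omega_t)^2/q(\omega_t)-q(R)$, which is bounded. Hence there are only finitely many such classes. After shrinking $\Def(X,L)$, the locus where any one of them has type $(1,1)$ is empty or is a connected smooth hypersurface through $o$.

Assume that $b_2(X)\ge5$, and take $K'=K$. By Claim \ref{bounded}, only finitely many primitive classes $R_1,\dots,R_r$ occur as MBM classes satisfying (\ref{separate}) at some point of $\Def(X,L)$. By Lemma \ref{mbm}, $R_i$ is an MBM class at every point of $\Def(X,L,R_i)$. So $q(R_i,\omega_t)$ does not vanish there, and it stays positive. The complement of $\Vr$ is therefore exactly the union of these hypersurfaces. The inequalities in (3) follow from Proposition \ref{inequality}, Claim \ref{bounded} and (\ref{area}).

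Assume that $b_2(X)=4$, so that $\Def(X,L)$ is a disk. On the open set $\Vr$ we have $h^0(\mathfrak L_t)=n+1$, so $\pi_*\mathfrak L$ commutes with base change there. It follows that the complement of $\Vr$ is the image under $\pi$ of the support of the cokernel of $\pi^*\pi_*\mathfrak L\to\mathfrak L$. This image is a proper analytic subset. After shrinking, it is empty or equal to $\{o\}$. In the second case, let $R_1$ be any primitive MBM class on $X$ satisfying (\ref{separate}).

It remains to treat $V$. We have $-q(E^\vee)=-4/q(E)\le4$. Taking $K'=4$, we see that only finitely many classes $E^\vee$ occur. If one of them occurs, a fixed multiple of it is effective on an open subset of $\Def(X,L,E^\vee)$. By semicontinuity it is effective on the whole hypersurface. As $q(E,L)<0$, this hypersurface does not meet $V$. So the complement of $V$ is the union of these hypersurfaces. Each of them lies in the complement of $\Vr$, and hence is one of the $\Def(X,L,R_i)$. This completes the proof.
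\end{proof}

\begin{proof}[Proof of Corollary \ref{walls}]
By Lemma \ref{lattice} and the surjectivity of the period map, some deformation of $X$ belongs to an isotropic pair. So Claim \ref{bounded} applies to $R$, and it gives the first bound. For the second, we use in Claim \ref{bounded} the vector $l$ of Lemma \ref{lattice} with $d(l)=q(l,R)=1$.
\end{proof}

\end{document}
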